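\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[mathscr]{euscript}
\usepackage{enumerate}

\def\eps{\epsilon}
\def\veps{\varepsilon}
\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\sL{{\mathscr L}}
\def\Lf{{\mathcal L}^{\operatorname{frac}}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\title[Fractional powers of non-self-adjoint Laplace-type operators]{An Inverse Problem for Fractional Powers of Non-Self-Adjoint Laplace-Type Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
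Let $P$ be any Laplace-type operator on a smooth complex vector bundle over a closed, connected manifold, and let $s>0$ be non-integer. We prove that the source-to-solution map of $P^s$ on any nonempty open set determines $s$, the manifold, the metric, the bundle, the connection, and the potential. The connection need not be unitary and the potential need not be Hermitian. No coefficient is assumed known on the observation set, and there is no condition on the spectrum or the geodesics. This extends a theorem of Chien for nonnegative self-adjoint operators. The main step is to recover a non-self-adjoint operator from its local heat kernel without a geometric control condition.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
The fractional Calder\'on problem, introduced in \cite{GSU}, asks for the coefficients of a nonlocal equation from measurements on an open set. Following \cite{Fei}, it was proved in \cite{FGKU} that local source-to-solution data for
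\[(-\Delta_g)^sv=f\]
determine a closed Riemannian manifold. The result was carried over to complete manifolds in \cite{CO} and to Dirac operators in \cite{QU}. Chien \cite{Chi} treated $(\nabla^*\nabla+A)^s$, $0<s<1$, for a unitary connection and a Hermitian potential with $\nabla^*\nabla+A\geq0$, assuming all structures known on the observation set. For the scalar equation, the metric on that set can be read from the data \cite{CR,FKU}. Terms added outside the power have also been studied: \cite{FKU} recovers $g$ and a complex $V$ from $(-\Delta_g)^s+V$ on any closed connected manifold of dimension $n\geq2$, and \cite{CC} allows a drift under geometric hypotheses.

In these works the operator under the power is self-adjoint. The geometry is ultimately obtained by the boundary control method \cite{BK,HLOS,KOP}, which computes norms of waves from the data. Without self-adjointness the data give only the pairing of a wave with a wave for the adjoint operator. Kurylev and Lassas \cite{KL97,KL98} solved the resulting non-self-adjoint Gel'fand problem, in its boundary formulation, under the Bardos--Lebeau--Rauch condition that every geodesic reaches the observation set. We know of no earlier result for arbitrary geometry.

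We remove self-adjointness without any geometric hypothesis, and we do not use boundary control. Our overall scheme comes from the preprints \cite{OAIa,OAIb} on the anisotropic Calder\'on problem for metrics and for unitary connections of rank two. There a mixed Green kernel is continued towards the diagonal at the frontier of a maximal matched region. Its moments, through a system of conformal Killing type, improve the agreement of the two metrics, and this permits further continuation. We use no theorem of those papers. Our analysis concerns a mixed \emph{heat} kernel, which exists globally from the outset and for which we find strictly pseudoconvex weights at every scale. The resulting estimates are insensitive to lower order terms.

\subsection{Laplace-type operators and source-to-solution maps}
Let $E$ be a smooth complex vector bundle of positive rank over a closed, connected manifold $M$ of dimension $n\geq1$. An operator $P$ on $E$ is of \textit{Laplace type} if locally
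\begin{equation}\label{eq_P}
P=-g^{jk}\partial_j\partial_k+L^j\partial_j+L^0,
\end{equation}
where $g$ is a smooth Riemannian metric and $L^j,L^0$ are arbitrary smooth complex matrices. Equivalently, $P=-\operatorname{tr}_g\nabla^2+A$ for a connection $\nabla$ and an endomorphism $A$. The triple $(g,\nabla,A)$ is determined by $P$ \cite[Chapter 2]{BGV}.

The spectrum of $P$ is discrete and lies in a region $|\im\lambda|^2\leq C(\re\lambda+C)$. Hence, for $\vartheta>\pi$ close to $\pi$, no nonzero eigenvalue has argument in $(\pi,\vartheta]$. Let $\mathcal C$ be the contour that follows both sides of the ray $\arg\lambda=\vartheta$ and a small circle about $0$, oriented positively around the nonzero spectrum. For $s>0$, Seeley's construction \cite{See} gives the classical pseudodifferential operator
\begin{equation}\label{eq_power}
P^{-s}:=\frac1{2\pi i}\int_{\mathcal C}\lambda^{-s}(\lambda-P)^{-1}\,d\lambda,\qquad \vartheta-2\pi\leq\arg\lambda\leq\vartheta .
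\end{equation}
Let $\Pi$ be the Riesz projector onto the generalized kernel of $P$. On $\operatorname{Ker}\Pi$, \eqref{eq_power} is the inverse of the principal power $P^s$.

\begin{definition}
For an open set $U\subset M$, the local fractional source-to-solution map is $\Lf f:=(P^{-s}f)|_U$, defined for $f\in C_0^\infty(U;E)\cap\operatorname{Ker}\Pi$.
\end{definition}

For nonnegative self-adjoint $P$ this is the map of \cite{Chi}.

\subsection{Main result and outline}
For $i=1,2$, let $(M_i,E_i,P_i)$ be as above and let $U_i\subset M_i$ be nonempty and open. Let $\tilde\Psi:E_2|_{U_2}\to E_1|_{U_1}$ be a smooth vector bundle isomorphism covering a diffeomorphism $\tilde\psi$, and write $\tilde\Psi^*f=\tilde\Psi^{-1}\circ f\circ\tilde\psi$. This map serves only to compare the data, and is not assumed to preserve any further structure.

\begin{thm}\label{thm_main}
Let $s_1,s_2\in(0,\infty)\setminus\mathbb N$, and let $\Lf_i$ be the source-to-solution map of $P_i^{s_i}$ on $U_i$. Suppose that $\tilde\Psi^*\Lf_1f=\Lf_2\tilde\Psi^*f$ whenever both sides are defined. Then $s_1=s_2$, and $\tilde\Psi$ extends to a vector bundle isomorphism $\Psi:E_2\to E_1$ with $\Psi^*P_1=P_2\Psi^*$. In particular, $\Psi$ covers an isometry $M_2\to M_1$ and identifies the connections and the potentials.
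\end{thm}

If the connections are compatible with Hermitian metrics and $\tilde\Psi$ is unitary on one fibre, then $\Psi$ is unitary by parallel transport. So Theorem \ref{thm_main} contains the main theorem of \cite{Chi} for smooth potentials.

The theorem fails for $s_1=s_2=1$. Indeed, if $P$ is invertible and $c\geq1$ is a nonconstant smooth function equal to $1$ on $U$, then $P$ and $cP$ have the same data, while their metrics have different volumes. Nor can sources and observations be placed in arbitrary disjoint sets, by the examples of \cite{Yli}.

Theorem \ref{thm_main} rests on the following solution of the interior Gel'fand problem.

\begin{thm}\label{thm_heat}
Suppose that $\tilde\Psi^*(e^{-tP_1}f|_{U_1})=(e^{-tP_2}\tilde\Psi^*f)|_{U_2}$ for all $t>0$ and $f\in C_0^\infty(U_1;E_1)$. Then $\tilde\Psi$ extends to a vector bundle isomorphism $\Psi:E_2\to E_1$, covering an isometry, with $\Psi^*P_1=P_2\Psi^*$.
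\end{thm}

In Section 2 we reduce Theorem \ref{thm_main} to Theorem \ref{thm_heat}. We then construct a kernel $K(t,x,y)$ on $M_2\times M_1$ that solves a heat equation in each variable but may grow like $e^{C/t}$. Section 3 uses Carleman estimates to lower this growth rate, as far as the difference of the metrics allows. Section 4 shows that a lower rate forces a smaller difference, and alternates the two steps. From now on we identify $U_1=U_2=U$, and the bundles over $U$, by $\tilde\Psi$.

\section{Transformation into a problem for a mixed heat kernel}

\subsection{Local identification of the operator and its heat kernel}
For points $x,y$ of a chart we always write
\[m=\tfrac12(x+y),\qquad u=x-y,\]
and $\nabla_m,\nabla_u$ refer to these variables. Kernels are taken with respect to Riemannian volume, and norms with respect to any auxiliary bundle metric. We recall some standard facts.

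\begin{lem}\label{lem_heat}
Let $P$ be of Laplace type with heat kernel $H(t,x,y)$, and let $0<t\leq1$.
\begin{enumerate}[(a)]
\item We have $\|e^{-tP}\|_{L^2\to H^k}\leq C_kt^{-k/2}$ and $|H|+|\nabla_{x,y}H|\leq Ct^{-C}e^{-d_g(x,y)^2/5t}$. In a small chart where $g$ is close to the Euclidean metric,
\begin{equation}\label{eq_gauss}
|H|+|\nabla_mH|+t^{1/2}|\nabla_uH|\leq Ct^{-n/2}e^{-|u|^2/6t}.
\end{equation}
\item (Observability) For every nonempty open $U$, $\|e^{-tP}v\|^2_{L^2(M)}\leq Ce^{C/t}\int_0^t\|e^{-t'P}v\|_{L^2(U)}^2\,dt'$.
\item (Unique continuation) If $\Omega$ is open and connected, a solution of $(\partial_t+P)v=0$ on $(0,\infty)\times\Omega$ that vanishes for all times on a nonempty open subset of $\Omega$ is zero.
\end{enumerate}
\end{lem}
\begin{proof}
The first bound in (a) follows from analyticity of the semigroup and elliptic regularity. The second follows from Davies' weighted energy estimate \cite{Dav} and interior regularity; first order terms are absorbed because $5>4$. The parametrix of \cite[Chapter 2]{BGV}, which requires no symmetry, satisfies \eqref{eq_gauss} since $\nabla_md_g^2=O(|u|^2)$. Its remainder is $O(t^k)$ in $C^1$, with $k$ as large as we wish, and also obeys the second bound. A weighted geometric mean of these two estimates gives \eqref{eq_gauss}.

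Parts (b) and (c) are the usual consequences of the parabolic Carleman estimates of \cite{FI,LL}. Those estimates are local in space and absorb all terms of order at most one. They therefore apply to \eqref{eq_P} componentwise, and patch together by a partition of unity.
\end{proof}

The next proof combines symbol recovery, as in \cite{FKU}, with a resolvent form of the moment argument of \cite{FGKU}.

\begin{prop}\label{prop_reduce}
Under the hypothesis of Theorem \ref{thm_main}, $s_1=s_2$ and the hypothesis of Theorem \ref{thm_heat} holds.
\end{prop}
\begin{proof}
On $U$, the operator $P_1^{-s_1}-P_2^{-s_2}$ vanishes on the common kernel of finitely many functionals with smooth densities, so it is smoothing. The principal symbols $|\xi|_{g_i}^{-2s_i}$ give $s_1=s_2=:s$ and $g_1=g_2$ on $U$. If $P_1-P_2$ has order $k\leq1$ on $U$ and principal symbol $\varsigma$, then by Seeley's local formulas $P_1^{-s}-P_2^{-s}$ has order $k-2-2s$ and principal symbol $-s|\xi|^{-2s-2}\varsigma$. Taking $k=1$ and then $k=0$ shows $P_1=P_2$ on $U$.

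Fix $f\in C_0^\infty(U)$ and $x\in U\setminus\operatorname{supp}f$. Choose one $\vartheta$ for both operators, and consider the meromorphic function
\[R(\lambda)=(P_1-\lambda)^{-1}f(x)-(P_2-\lambda)^{-1}f(x).\]
For $\re\lambda$ large and negative, $R(\lambda)=\int_0^\infty e^{\lambda t}(e^{-tP_1}f-e^{-tP_2}f)(x)\,dt$. Since $|e^{-tP_i}f(x)|\leq Ce^{Ct-c/t}$, we get $R(re^{i\vartheta})=O(e^{-c'\sqrt r})$ as $r\to\infty$.

For all large integers $k\geq k_0$, the section $P_1^kf=P_2^kf$ lies in the domain of both maps $\Lf_i$. Moreover $(P_i-\lambda)^{-1}P_i^kf(x)=\lambda^k(P_i-\lambda)^{-1}f(x)$. Hence $\int_{\mathcal C}\lambda^{k-s}R(\lambda)\,d\lambda=0$. If $k_0$ is large we can shrink the circle to a point, and since $e^{2\pi is}\neq1$,
\[\int_0^\infty r^{k-s}R(re^{i\vartheta})\,dr=0,\qquad k\geq k_0.\]
Thus all even moments of the exponentially decaying function $\rho^{2k_0-2s+1}R(\rho^2e^{i\vartheta})$, $\rho>0$, vanish. Its cosine transform is analytic in a strip and is therefore zero. So $R\equiv0$, and $e^{-tP_1}f(x)=e^{-tP_2}f(x)$ by uniqueness of the Laplace transform. The heat kernels agree off the diagonal of $U\times U$, and on it by continuity.
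\end{proof}

\subsection{The mixed heat kernel}
For the rest of the paper we assume the hypothesis of Theorem \ref{thm_heat}. Differentiating at $t=0$ gives $P_1=P_2$ on $U$. Set
\[\cD_i:=\operatorname{span}\{e^{-tP_i}f:t>0,\ f\in C_0^\infty(U)\}\subset C^\infty(M_i;E_i).\]
This space is invariant under $P_i$ and $e^{-tP_i}$. It is dense in $C^\infty$. Indeed, if a distribution $w$ annihilates it, then $e^{-tP_i'}w=0$ on $U$, where $P_i'$ is the transpose, and $w=0$ by Lemma \ref{lem_heat}(c). In particular, any finite jets at finitely many points are attained by an element of $\cD_i$.

\begin{prop}\label{prop_mixed}
There is a linear bijection $\cT:\cD_1\to\cD_2$ with $\cT e^{-tP_1}f=e^{-tP_2}f$ for $f\in C_0^\infty(U)$, and $\cT P_1=P_2\cT$. The operator $e^{-tP_2}\cT$ has a smooth kernel $K(t,x,y)$ on $(0,\infty)\times M_2\times M_1$, and
\begin{equation}\label{eq_K}
(\partial_t+P_{2,x})K=0=(\partial_t+P'_{1,y})K,\qquad |K|+|\nabla_{x,y}K|\leq Ce^{C/t}\quad(t\leq1).
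\end{equation}
\end{prop}
\begin{proof}
Let $v_i=\sum_ke^{-t_kP_i}f_k$. Then $e^{-tP_1}v_1=e^{-tP_2}v_2$ on $U$ for all $t>0$, so observability gives
\[\|e^{-tP_2}v_2\|_{L^2}\leq Ce^{C/t}\|v_1\|_{L^2},\qquad t\leq1.\]
Hence $v_1=0$ implies $v_2=0$, and conversely by symmetry. This defines $\cT$, which intertwines the semigroups and their generators. The operator $e^{-tP_2}\cT$ extends to a bounded operator $K(t)$ on $L^2$ of norm at most $Ce^{C/t}$, and $K(t_1+t_2+t_3)=e^{-t_1P_2}K(t_2)e^{-t_3P_1}$. Lemma \ref{lem_heat}(a) now gives the remaining claims.
\end{proof}

In coordinates $z=(x,y)$, with dual variables $(\tau,\xi,\eta)$ to $(t,x,y)$, put
\[p_x=i\tau+g_2^{jk}(x)\xi_j\xi_k,\quad p_y=i\tau+g_1^{jk}(y)\eta_j\eta_k,\quad p_1=\tfrac12(p_x+p_y),\quad p_2=\tfrac12(p_x-p_y).\]
With $D=-i\partial$, \eqref{eq_K} implies
\begin{equation}\label{eq_ineq}
|p_1(z,D)K|+|p_2(z,D)K|\leq C(|K|+|\nabla_zK|).
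\end{equation}
The lower order terms of $P_1,P_2$ enter our Carleman estimates only through this inequality.

\subsection{Matched sets and adapted coordinates}
\begin{definition}
An open set $\Omega\subset M_2$ is \textit{matched} if there are a local diffeomorphism $\psi:\Omega\to M_1$ and a smooth family of isomorphisms $\Psi_x:E_{2,x}\to E_{1,\psi(x)}$ such that $\cT v=\Psi^*v$ on $\Omega$ for all $v\in\cD_1$.
\end{definition}

The set $U$ is matched by the identity. By density of $\cD_1$, both $\psi(x)$ and $\Psi_x$ are unique, so a union of matched sets is matched. Density also gives $\Psi^*P_1=P_2\Psi^*$, so $\psi$ is a local isometry. By density of $\cD_2$, $\psi$ is injective.

Let $\Omega$ be a component of the largest matched set that meets $U$. We must show $\Omega=M_2$. If $H_i$ is the heat kernel of $P_i$, then for $x^*\in\Omega$, $x\in M_2$ and $y\in M_1$,
\begin{equation}\label{eq_cross}
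K(t,x^*,y)=\Psi_{x^*}^{-1}H_1(t,\psi(x^*),y),\qquad K(t,x,\psi(x^*))\Psi_{x^*}=H_2(t,x,x^*).
\end{equation}
The first identity follows from $e^{-tP_2}\cT=\cT e^{-tP_1}$. The second holds for $x^*\in U$, since $K(t)f=e^{-tP_2}f$ for $f\in C_0^\infty(U)$. Both of its sides solve the heat equation for $P_2'$ in $x^*$, so it holds on $\Omega$ by unique continuation.

\begin{lem}\label{lem_coord}
Suppose $\Omega\neq M_2$. There are charts $x=(x',x_n)$ and frames, centered at a point of $\partial\Omega$ and at a point of $M_1$, and a constant $c_0>0$, such that:
\begin{enumerate}[(a)]
\item $g_i^{jn}=\delta^{jn}$ and $g_i(0)=\operatorname{Id}$ for $i=1,2$;
\item the part $\cO:=\{x_n<c_0|x'|^2\}$ of the chart lies in $\Omega$, and $\psi$ and $\Psi$ are the identity on $\cO$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $q\in\Omega$ at a small distance $R$ from $M_2\setminus\Omega$, a nearest point $p\in\partial\Omega$, and the midpoint $q_0$ of the segment $qp$. Near $p$ use polar normal coordinates about $q_0$, with $x_n=d(\cdot,q_0)-R/2$ and $x'$ normalized at $p$. On $M_1$ use polar normal coordinates about $\psi(q_0)$, with the angles transported by $d\psi$. The ball of radius $R$ about $q$ is convex and $\psi$ is a local isometry on it, so there $\psi$ is the identity in coordinates. The boundary of this ball is tangent to $\{x_n=0\}$ at $p$, and the principal curvatures of the two spheres are close to $1/R$ and $2/R$. So the ball contains $\cO$ if $c_0$ and the chart are small.

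Choose sections $v_k\in\cD_1$ forming a frame near $0$, and let $\Theta$ be the smooth bundle map sending $v_k$ to $\cT v_k$. For all $v\in\cD_1$ we have $\cT v=\Theta v$ on $\cO$, and hence at $0$. Since $\cD_2$ is dense, $\Theta(0)$ is onto. So $(\cT v_k)$ is also a frame near $0$, and we use these two frames.
\end{proof}

We assume $\Omega\neq M_2$ and work in these coordinates until we reach a contradiction. Shrink the chart so that both metrics are close to Euclidean. Let $\cB$ be a closed cube centered at $0$, much smaller than the chart, and set
\[\cB_\sigma:=\cB\cap\{x_n\leq\sigma\},\qquad \Gamma:=g_2^{-1}-g_1^{-1}.\]
Points of $\cB_\sigma\setminus\cO$ satisfy $x_n\geq0$ and $|x|=O(\sqrt\sigma)$. By \eqref{eq_cross}, $K$ satisfies \eqref{eq_gauss} whenever $x\in\cO$ or $y\in\cO$. Since $\Gamma=0$ for $x_n<0$,
\begin{equation}\label{eq_flat}
\|\Gamma\|_{C^J(\cB_\sigma)}=O(\sigma^k)\quad\text{for all }J,k.
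\end{equation}
Let $\theta,\zeta$ be dual to $m,u$. In terms of the complex bilinear forms $G=\frac12(g_2^{-1}(x)+g_1^{-1}(y))$ and $B=\frac12(g_2^{-1}(x)-g_1^{-1}(y))$,
\begin{equation}\label{eq_symbols}
p_1=i\tau+G(\zeta,\zeta)+\tfrac14G(\theta,\theta)+B(\theta,\zeta),\qquad
p_2=G(\theta,\zeta)+B(\zeta,\zeta)+\tfrac14B(\theta,\theta).
\end{equation}
By Taylor's formula, there are fixed smooth matrices $B_j$ with
\begin{equation}\label{eq_B}
B=\tfrac12\Gamma(x)+\textstyle\sum_ju_jB_j(x,y).
\end{equation}

\section{Carleman estimates and growth of the mixed kernel}

\subsection{Admissible weights}
Consider, more generally, symbols $p_1=i\tau+q_1(z,\omega)$ and $p_2=q_2(z,\omega)$, where $q_1,q_2$ are real quadratic forms in $\omega$ with smooth coefficients. Let $\phi(t,z)$ be smooth and real. A complex covector $(\tau,\omega)$ at $(t,z)$ is \textit{characteristic} if its imaginary part is $d\phi$ and $p_1=p_2=0$ there. For a linear combination $p$ of $p_1,p_2$ with constant complex coefficients, set
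\begin{equation}\label{eq_levi}
W=(W_t,W_z):=(\partial_\tau p,\partial_\omega p),\qquad \sL(p):=\phi''(W,\overline W)+\im(\overline W_z\cdot\partial_zp),
\end{equation}
where $\phi''$ is the Hessian in $(t,z)$. By the chain rule, $\sL(p)$ is the Poisson bracket $\{\re p_\phi,\im p_\phi\}$ of the conjugated symbol $p_\phi=p(z,\cdot+i\,d\phi)$.

\begin{definition}
The weight $\phi$ is \textit{admissible} at $(t,z)$ if, for each characteristic covector there, some linear combination $p$ has $\sL(p)>0$.
\end{definition}

This is H\"ormander's pseudoconvexity condition \cite[Chapter XXVIII]{Hor}, except that the equation may be chosen according to the covector.

\begin{lem}\label{lem_cell}
Let $Q\Subset Q^*$ be bounded convex open sets, and let $\phi$ be admissible on $\overline{Q^*}$. Assume that either
\begin{enumerate}[(a)]
\item $q_1$ is positive definite, or
\item $z=(m,u)$, $q_1=\zeta\cdot\zeta$, $q_2=\theta\cdot\zeta$, and $\phi''_{uu}$ is positive definite.
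\end{enumerate}
Given $C_1$, there are $C,h_*,J$ and a $C^J(\overline{Q^*})$-neighborhood of $(q_1,q_2,\phi)$ in which the following holds. If $0<h\leq h_*$ and a smooth vector-valued $K$ satisfies $|p_j(z,hD)K|\leq C_1h(|K|+|h\nabla_zK|)$ on $Q^*$ for $j=1,2$, then
\[\int_Qe^{2\phi/h}(|K|^2+|h\nabla_zK|^2)\leq Ch\int_{Q^*}e^{2\phi/h}(|K|^2+|h\nabla_zK|^2).\]
\end{lem}
\begin{proof}
Put $\mathsf P_j=e^{\phi/h}p_j(z,hD)e^{-\phi/h}$. For scalar $w$ supported in a fixed compact subset of $Q^*$, put $[w]=h^{-1/2}(\|\mathsf P_1w\|+\|\mathsf P_2w\|)$. We first show
\begin{equation}\label{eq_grad}
\|h\nabla_zw\|\leq C(\|w\|+[w]).
\end{equation}
In case (a), integrate $\re(\mathsf P_1w,w)$ by parts. In case (b), the same computation gives
\[\|h\nabla_uw\|\leq\eps\|h\nabla_zw\|+C_\eps(\|w\|+[w]),\]
where $\eps$ is as small as we wish if the neighborhood is small. The antisymmetric part of $\mathsf P_2$ has order one, so $h^{-1}[\mathsf P_2^*,\mathsf P_2]$ is a semiclassical differential operator of order two in $z$. Up to small errors, the quadratic part of its symbol is $2\phi''_{zz}((\zeta,\theta),(\zeta,\theta))\geq c|\theta|^2-C|\zeta|^2$. Since $\|\mathsf P_2w\|^2\geq([\mathsf P_2^*,\mathsf P_2]w,w)$, integration by parts gives $\|h\nabla_mw\|\leq C(\|h\nabla_uw\|+\|w\|+[w])$. This proves \eqref{eq_grad}.

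Let $\chi_1=\chi_1(hD_z)$ and $\chi_2=\chi_2(hD_t)$ be compactly supported cutoffs with values in $[0,1]$, equal to one on balls of radii $R_1$ and $R_2$. Solving for $hD_t$ in $\mathsf P_1$, we find
\begin{equation}\label{eq_high}
\|(1-\chi_1\chi_2)w\|\leq R_1^{-1}\|h\nabla_zw\|+R_2^{-1}(\|\mathsf P_1w\|+C_{R_1}\|w\|).
\end{equation}
The remaining compact part of phase space has a finite cover by open sets, on each of which some fixed combination $p$ satisfies either $p_\phi\neq0$ or $\sL(p)>0$. Let $\mathsf P$ be the corresponding combination of $\mathsf P_1,\mathsf P_2$, and let $\mathsf X$ quantize a cutoff supported in that set. The principal symbol of $[\mathsf P^*,\mathsf P]$ is $2h\sL(p)$. So ellipticity in the first case, and G\aa rding's inequality \cite[Chapter 4]{Zwo} in the second, give
\[\|\mathsf Xw\|\leq Ch^{-1/2}\|\mathsf P\mathsf Xw\|+Ch^{1/2}\|w\|\leq C[w]+Ch^{1/2}\|w\|.\]
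Sum over a partition of unity and use \eqref{eq_grad} and \eqref{eq_high}, choosing $R_1$ large, then $R_2$ large, then $h$ small. We obtain $\|w\|+\|h\nabla_zw\|\leq C[w]$. Only strict inequalities on compact sets and finitely many derivatives were used, so the estimate is uniform in a $C^J$-neighborhood. Finally, apply it to the components of $\chi e^{\phi/h}K$, where $\chi\in C_0^\infty(Q^*)$ equals one on $Q$. The commutators with $\chi$ carry a factor $h$.
\end{proof}

We return to the mixed kernel and measure its growth by
\[\cG(z_0):=\limsup_{t\to0,\ z\to z_0}t\log(|K|+|\nabla_zK|).\]
This function is upper semicontinuous, and bounded above by \eqref{eq_K}. If $F$ is continuous and $\cG+F<0$ on a compact set, then $|K|+|\nabla_zK|\leq Ce^{-(F+c)/t}$ there for $t\leq1$, with $c>0$.

\begin{lem}\label{lem_touch}
Let $F$ be smooth with $\cG+F\leq0$ near $z_0$. If $F/t$ is admissible at $(1,z_0)$, then $\cG(z_0)+F(z_0)<0$.
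\end{lem}
\begin{proof}
Here $q_1$ is positive definite, so characteristic covectors are locally bounded and admissibility is an open condition. Choose $\varrho$ so small that admissibility and the inequality $\cG+F\leq0$ hold for $|t-1|,|z-z_0|\leq2\varrho$. Let $\chi:(0,\infty)\to[-1,1]$ be smooth, equal to $-1$ near $0$ and to $1$ near $\infty$. For $t_*>0$ set
\[F_*=F-\eps|z-z_0|^2+\tfrac12\eps\varrho^2\chi(t/t_*),\qquad \mathfrak e=e^{2F_*/t}(|K|^2+|t\nabla_zK|^2).\]
Substitute $t=hT$. Then \eqref{eq_ineq} becomes the hypothesis on $K$ in Lemma \ref{lem_cell}, and $F_*/T$ is within $O(\eps)$ of $F/T$ in $C^J$, uniformly in $h$ and $t_*$. Fix $\eps$ small and sum Lemma \ref{lem_cell} over a geometric sequence of values of $h$. For some $t_1$ independent of $t_*$,
\[\int_0^{t_1}\!\!\int_{|z-z_0|<\varrho}\mathfrak e\leq\frac12\int_0^{2t_1}\!\!\int_{|z-z_0|<2\varrho}\mathfrak e.\]
Both sides are finite, because $\chi=-1$ near $0$. The regions $t\geq t_1$ and $|z-z_0|\geq\varrho$ contribute a bounded amount, since $F_*\leq F-\eps\varrho^2/2$ on the latter. So the left side is bounded independently of $t_*$. Letting $t_*\to0$ shows that $e^{(F(z_0)+c)/t}K$ is square integrable near $(0,z_0)$ for some $c>0$. Interior estimates for the average of the two equations \eqref{eq_K}, on cylinders of radius $t$ and duration $t^2$, now give $\cG(z_0)\leq-F(z_0)-c$.
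\end{proof}

We apply this by sliding. Let $F_\eps$, $0<\eps\leq\eps_0$, be a continuous family with $\cG+F_{\eps_0}<0$ on a compact set $Z$. Then $\cG+F_\eps<0$ on $Z$ for all $\eps$, unless $\max_Z(\cG+F_\eps)=0$ for some $\eps$. We call a point where such a maximum is attained a \textit{contact point}.

\subsection{Gaussian bounds near the frontier}
Let $b(x,y)=\chi(|x-y|^2)/8$, where $\chi$ is smooth, concave and nondecreasing, $\chi(r)=r$ for $r\leq(\operatorname{diam}\cB)^2$, and $\chi$ is constant for $r\geq2(\operatorname{diam}\cB)^2$. Extend $b$ by this constant to $\cB\times M_1$. Since $g_1$ is close to Euclidean,
\[b\leq\tfrac15d_{g_1}^2,\qquad |d_yb|_{g_1}^2\leq\tfrac34b,\qquad |d_xb|^2\leq b.\]
In particular, $\cG\leq-b$ when $x\in\cO$.

\begin{lem}\label{lem_first}
There are $\Lambda,\gamma,\delta_0>0$ such that $\cG\leq\Lambda x_n^{1+\gamma}-b$ on $Z=(\cB_{\delta_0}\setminus\cO)\times M_1$.
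\end{lem}
\begin{proof}
Let $C_*\geq1$ be an upper bound for $\cG+b$. For a large $N$, take $\gamma=1/N$, $\delta_0=N^{-2}$, and $\Lambda\geq N^2$ with $\Lambda\delta_0^{1+\gamma}>C_*$. We slide
\[F_\eps=b-a(x_n),\qquad a=\Lambda(x_n+\eps)^{1+\gamma},\qquad0<\eps\leq\delta_0.\]
At a contact point $a\leq C_*$, so $x_n+\eps<\delta_0$, and $\cG+F_\eps\leq0$ in a full neighborhood. Moreover
\begin{equation}\label{eq_a1}
a'\geq N^2a,\qquad a'^2\geq N^2a,\qquad aa''\leq a'^2/N.
\end{equation}
By Lemma \ref{lem_touch}, it suffices to prove admissibility there. We use a fixed finite atlas in $y$, and implied constants are independent of $N$.

A characteristic covector has $\re(i\tau)=b-a$, $\im\eta=d_yb$ and $\im\xi=d_xb-a'dx_n$. The equation $\re p_y=0$ gives $|\re\eta|^2_{g_1}\leq a-b/4$. Hence $b\leq4a$ and $|\eta|+|db|=O(\sqrt a)$. Then $|\xi_n|\geq a'/2$, and $\re p_x=0$ gives $|\xi|=O(a')$. Take $p=p_y+\mu p_x$, where $2\mu a'\xi_n=iNa$. Then
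\[|\mu|\leq Na/a'^2\leq1/N,\quad W_t=i(1+\mu),\quad a'W_{x_n}=iNa,\quad W_x=O(Na/a'),\quad W_z=O(\sqrt a).\]
For $\phi=F_\eps/t$ at $t=1$,
\[\phi''(W,\overline W)=F_\eps''(W_z,\overline W_z)-2\re\big(\overline W_t\,dF_\eps(W_z)\big)+2F_\eps|W_t|^2.\]
By \eqref{eq_a1} the first term is at least $-Na-O(a)$. The second is $2Na+O(a)$ and the third is $O(a)$. The last term of \eqref{eq_levi} is $O(a^{3/2}+N^2a^2/a')=O(a)$. So $\sL(p)\geq(N-O(1))a>0$ for large $N$. There is no contact point, and we let $\eps\to0$.
\end{proof}

That lemma used only the first identity in \eqref{eq_cross}. The next step uses both.

\begin{prop}\label{prop_second}
Let $\beta<1/8$ and $k\geq3$. There is $C$ such that $\cG\leq C\sigma^k-\beta|u|^2$ on $\cB_\sigma\times\cB$ for all small $\sigma>0$.
\end{prop}
\begin{proof}
If $x$ or $y$ lies in $\cO$, then $\cG\leq-|u|^2/6$. We claim that for some small $\delta$,
\begin{equation}\label{eq_claim}
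\cG\leq Cm_n^k-|u|^2/8\quad\text{on }Z=\{x,y\in\cB\setminus\cO:m_n\leq\delta\}.
\end{equation}
Since $m_n\leq\sigma+|u|$, the claim gives the proposition for $|u|\leq c$, with $c$ small. Lemma \ref{lem_first} gives it for $|u|\geq c$.

To prove \eqref{eq_claim}, slide
\[F_\eps=|u|^2/8-a(m_n),\qquad a=2\Lambda(2\delta)^{1+\gamma}\big((m_n+\eps)/\delta\big)^k,\qquad0<\eps\leq\delta.\]
On $Z$ we have $0\leq x_n\leq2m_n$. So Lemma \ref{lem_first} gives $\cG+F_\eps<0$ whenever $m_n+\eps\geq\delta$. Thus the sliding can start, and $\cG+F_\eps\leq0$ in a full neighborhood of any contact point. It remains to prove admissibility on $Z$.

Put $\varrho^2=a+a'^2/4$. Below, $o(\cdot)$ refers to $\delta\to0$ and is uniform on $Z$ and in $\eps$. We have $aa''\leq a'^2$, $a/a'=O(\delta)$ and $a'=O(\delta^\gamma)$. Also $G=\operatorname{Id}+o(1)$ and $B=o(1)$. A characteristic covector has $\im\zeta=u/4$, $\im\theta=-a'dm_n$ and $\re(i\tau)=2|\im\zeta|^2-a$. So $\re p_1=0$ in \eqref{eq_symbols} yields
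\begin{equation}\label{eq_char}
|\zeta|^2+\tfrac14|\re\theta|^2=(1+o(1))\varrho^2.
\end{equation}
Thus $u,\zeta,\theta=O(\varrho)$, while $\varrho^2=o(a')=o(|\theta|)$. Since $a\geq m_n^k$ for small $\delta$, \eqref{eq_flat} and \eqref{eq_B} give $B,\nabla_mB=O(\varrho)$. Hence $p_2=0$ implies $\theta\cdot\zeta=o(|\theta|\varrho)$.

Take $p=p_2+\mu p_1$. Then $W_t=i\mu$, and $W_{m_n}=\zeta_n+\mu\theta_n/2$ by Lemma \ref{lem_coord}(a). Choose
\[\mu=\frac{a'\zeta_n}{ia-a'\theta_n/2},\qquad\text{so that}\qquad a'W_{m_n}=aW_t.\]
The denominator has imaginary part $a+a'^2/2$. Therefore
\begin{equation}\label{eq_mu}
|\mu|\varrho=O(|\theta|),\qquad|\mu|^2\leq1-\frac{a^2}{(a+a'^2/2)^2}+o(1).
\end{equation}
It follows that $W_u=\theta+2\mu\zeta+o(|\theta|)$ and $W_m=O(\varrho)$. Also $\partial_mp=O(|\theta|\varrho)$ and $\partial_up=O(\varrho^2)$. So the last term of \eqref{eq_levi} is $o(|\theta|^2)$. For the Hessian at $t=1$ we get
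\begin{align*}
\phi''(W,\overline W)&=\tfrac14|W_u-uW_t|^2-a''|W_{m_n}|^2+2a'\re(W_{m_n}\overline W_t)-2a|W_t|^2\\
&\geq\tfrac14|\theta+2\mu\overline\zeta|^2-a|\mu|^2+o(|\theta|^2)
=\tfrac14|\theta|^2+|\mu|^2(|\zeta|^2-a)+o(|\theta|^2).
\end{align*}
By \eqref{eq_char},
\[4\sL(p)\geq a'^2+(1-|\mu|^2)|\re\theta|^2+o(|\theta|^2).\]
If $a'^2\leq a$, then $|\mu|^2\leq5/9+o(1)$ by \eqref{eq_mu}. If $a'^2\geq a$, then $|\theta|=O(a')$ and $|\mu|^2\leq1+o(1)$. In both cases $\sL(p)>0$ for small $\delta$. Letting $\eps\to0$ proves \eqref{eq_claim}.
\end{proof}

\subsection{An estimate uniform in the scale}
To cross the frontier we need to control constants as well as exponential rates. With $d\nu=t^{n/2-1}dx\,dy\,dt$, define
\[I(\beta,\veps,\sigma):=\int_{(0,\veps)\times\cB_\sigma\times\cB}e^{2(\beta|u|^2-\veps)/t}\big(|K|^2+|\nabla_mK|^2+t|\nabla_uK|^2\big)\,d\nu.\]

\begin{prop}\label{prop_step}
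There are $c_1\in(0,1/100)$, $C_2$ and $J$ with the following property. Let $0<\veps,\sigma\leq c_1$, $1/8-c_1\leq\beta\leq1/8$ and $\veps^{1/40}\leq\kappa\leq c_1$. If
\begin{equation}\label{eq_close}
\|\Gamma\|_{C^J(\cB_\sigma)}\leq\veps^{3/4},
\end{equation}
then $I(\beta-2\kappa,\veps^{5/4},\sigma-2\kappa)\leq\kappa^{-C_2}\big(I(\beta,\veps,\sigma)+|\log\veps|\big)$.
\end{prop}
\begin{proof}
\textit{Step 1: a compact family of models.} Let $\alpha_1,\alpha_2\geq0$ and $Y_0\in\RR^n$ satisfy $\alpha_1+\alpha_2+|Y_0|^2=1$. Let $Q^*=\{|T-1|,|X|,|Y-Y_0|<1/2\}$, and define $Q$ with $1/4$ in place of $1/2$. Let $\tau,\theta,\zeta$ be dual to $T,X,Y$, and consider
\begin{equation}\label{eq_model}
p_1=i\tau+\zeta\cdot\zeta,\quad p_2=\theta\cdot\zeta,\quad\phi=\frac{|Y|^2}{8T}-N+\alpha_2\log R,\qquad R=1-X_n,\quad N=\frac{\alpha_1}{TR^5}.
\end{equation}
A characteristic covector satisfies
\[\im\zeta=Y/4T,\qquad|\zeta|^2=N/T,\qquad\theta\cdot\zeta=0,\qquad|\theta|\geq(5N+\alpha_2)/R.\]
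If $\alpha_1=\alpha_2=0$ there is none, since then $Y\neq0$ on $\overline{Q^*}$. Otherwise take $p=p_2+\mu p_1$, so that $W=(i\mu,\zeta,\theta+2\mu\zeta)$. Choose $i\mu=5T\zeta_n/R$, so that $W$ annihilates $TR^5$. Then
\begin{align*}
\sL(p)&=\frac{|\theta+2\mu\overline\zeta|^2}{4T}-\frac{N|\mu|^2}{T^2}-\frac{(5N+\alpha_2)|\zeta_n|^2}{R^2}\\
&=\frac{|\theta|^2}{4T}-\frac{(5N+\alpha_2)|\zeta_n|^2}{R^2}\geq\frac{(5N+\alpha_2)(N+\alpha_2)}{4TR^2}>0.
\end{align*}
So case (b) of Lemma \ref{lem_cell} applies. The parameters range over a compact set. Hence, after translating $Y$, the lemma holds with fixed constants for all triples within a fixed $C^J$-distance of a model.

\textit{Step 2: rescaling.} We will fix $\iota\in(0,1)$ small, then $C_0$ large, then $c_1$ small. Let $r=\sigma-m_n$, and let $\mathcal Z$ be the part of $(0,\veps)\times\cB_\sigma\times\cB$ where $r>0$. Note that $r\leq1$ there. For $t_*>0$, define on $\mathcal Z$
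\begin{gather*}
a=\veps^{3/2}r^{-5}\big(1+(t_*/t)^\iota\big),\qquad\Phi=\frac{(\beta-\kappa)|u|^2-a}t+C_0\log r,\\
\ell^2=a+C_0t+|u|^2,\qquad h=t/\ell^2\leq1/C_0,\qquad
\mathfrak e=e^{2\Phi}\big(|K|^2+h^2r^2|\nabla_mK|^2+ht|\nabla_uK|^2\big).
\end{gather*}
Consider the region
\[\mathcal R=\{t<\veps/2,\ \ a<\veps,\ \ \kappa|u|^2<\veps,\ \ x,y\notin\cO\}\subset\mathcal Z.\]
Since $t_*>0$, the time $t$ is bounded away from zero on $\mathcal R$, and so $\int_{\mathcal R}\mathfrak e\,d\nu<\infty$. On $\mathcal R$ we have
\[\veps^{1/10}\leq r\leq\sigma,\qquad\veps^{3/2}\leq\ell^2\leq(1+C_0+\kappa^{-1})\veps,\qquad|x|+|y|=O(\sqrt\sigma).\]
In particular, $r$ and $\ell/r$ tend to zero with $c_1$.

Fix a point of $\mathcal R$, and mark values there with the subscript $0$. Substitute
\[t=t_0T,\qquad m=m_0+r_0X,\qquad u=\ell_0Y,\]
and put $(\alpha_1,\alpha_2,Y_0)=(a_0/\ell_0^2,\,C_0t_0/\ell_0^2,\,u_0/\ell_0)$. The image of $Q^*$ lies in $\mathcal Z$. Multiply the two operators in \eqref{eq_ineq} by $h_0^2\ell_0^2$ and $h_0^2r_0\ell_0$. With semiclassical parameter $h_0$, their symbols become
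\[i\tau+G(\zeta,\zeta)+\frac{\ell_0^2}{4r_0^2}G(\theta,\theta)+\frac{\ell_0}{r_0}B(\theta,\zeta),\qquad
G(\theta,\zeta)+\frac{r_0}{\ell_0}B(\zeta,\zeta)+\frac{\ell_0}{4r_0}B(\theta,\theta).\]
Since $\ell_0\leq r_0\leq1$, the hypothesis on $K$ in Lemma \ref{lem_cell} holds with a fixed $C_1$. By \eqref{eq_B}, \eqref{eq_close} and $\ell_0\geq\veps^{3/4}$, we have $B=O(\ell_0)$ in $C^J(\overline{Q^*})$. So these symbols tend to those of \eqref{eq_model} as $c_1\to0$. Up to an additive constant, $h_0\Phi$ is within $O(c_1+\iota)$ of the model weight in $C^J$.

The quantities $t,r,\ell,h$ vary by bounded factors on $Q^*$, independently of all parameters. Lemma \ref{lem_cell} therefore gives, for the image cells,
\[\int_Q\mathfrak e\,d\nu\leq\frac C{C_0}\int_{Q^*}\mathfrak e\,d\nu,\]
with $C$ independent of $C_0$. The same bounded variation lets us cover $\mathcal R$ by such cells $Q$, with the cells $Q^*$ having overlap bounded in terms of $n$. To do so, take a maximal disjoint family of cells centered in $\mathcal R$ and shrunk by a fixed small factor. Summing, and absorbing the integral over $\mathcal R$ for large $C_0$, we get
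\begin{equation}\label{eq_max}
\int_{\mathcal R}\mathfrak e\,d\nu\leq\int_{\mathcal Z\setminus\mathcal R}\mathfrak e\,d\nu.
\end{equation}

\textit{Step 3: comparison of weights.} Where $t\geq\veps/2$, $a\geq\veps$ or $\kappa|u|^2\geq\veps$, we have $\Phi\leq(\beta|u|^2-\veps)/t+2$. These points contribute at most $CI(\beta,\veps,\sigma)$ to the right side of \eqref{eq_max}. By \eqref{eq_gauss}, the points with $x\in\cO$ or $y\in\cO$ contribute at most
\[C\int_0^\veps e^{-2\veps^{3/2}/t}\,\frac{dt}t\leq C|\log\veps|.\]
These bounds do not depend on $t_*$. By Fatou's lemma, with $t_*=0$ from now on,
\[\int_{\mathcal Z}\mathfrak e\,d\nu\leq C\big(I(\beta,\veps,\sigma)+|\log\veps|\big).\]
Finally, consider the integrand of $I(\beta-2\kappa,\veps^{5/4},\sigma-2\kappa)$. Where $\kappa|u|^2\geq\veps$, it is at most the integrand of $I(\beta,\veps,\sigma)$. Elsewhere $|u|\leq\kappa$, so $r\geq\kappa$ and $2a\leq\veps^{5/4}$. There the integrand is at most
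\[r^{-2C_0-2}h^{-2}e^{-2(\kappa|u|^2+a)/t}\,\mathfrak e\leq C\kappa^{-2C_0-4}\,\mathfrak e,\]
because $h^{-1}=C_0+(a+|u|^2)/t$. The proposition follows.
\end{proof}

\section{Proof of the Theorems}

\subsection{Recovery of the metric}
We now show that a bound on $I$ implies \eqref{eq_close}. This is the counterpart of the moment argument of \cite{OAIb}. In our coordinates, the Killing-type system reduces to ordinary differential equations.

Complete the frame $(v_k)$ of Lemma \ref{lem_coord} to a finite family in $\cD_1$ whose $1$-jets form a basis at $0$. We may assume $\cB$ was chosen so small that they form a basis at each of its points. There is then a unique first order operator $S$ on $\cB$, with smooth matrix coefficients, that agrees with $\cT$ on this family. In our frames $\cT$ fixes the constant sections, so
\[S=\operatorname{Id}+V,\qquad V=V^j\partial_j,\qquad V^j=0\text{ on }\cO.\]

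\begin{prop}\label{prop_moment}
Let $\beta\geq1/10$, let $\sigma,\veps>0$ be sufficiently small, and suppose $I(\beta,\veps,\sigma)\leq\veps^{-1/10}$. Then \eqref{eq_close} holds. Moreover, with constants independent of $\beta,\sigma,\veps$,
\begin{equation}\label{eq_moment}
\|V^j\|_{L^2(\cB_\sigma)}\leq C\veps^{9/20},\qquad\|\cT v-Sv\|_{L^2(\cB_\sigma)}\leq C_v\veps^{19/20}\quad(v\in\cD_1).
\end{equation}
\end{prop}
\begin{proof}
There is $t\in(\veps/2,\veps)$ with $t^{n/2}\iint_{\cB_\sigma\times\cB}e^{2\beta|u|^2/t}|K|^2\leq C\veps^{-1/10}$. By Cauchy--Schwarz, the functions $\mathfrak m_k(x)=\int_\cB|K(t,x,y)||x-y|^k\,dy$ satisfy
\[\|\mathfrak m_k\|_{L^2(\cB_\sigma)}\leq C\veps^{k/2-1/20},\qquad k=1,2.\]
The functions in \eqref{eq_moment} vanish on $\cO$, so let $x\in\cB_\sigma\setminus\cO$. For $y\notin\cB$, Lemma \ref{lem_first} gives $|K|\leq Ce^{-c/t}$, uniformly for small $\sigma$. Also $\cT v=K(t)v+O_v(t)$. Expanding $v$ about $x$, we obtain
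\[\cT v(x)=k^0(x)v(x)+k^j(x)\partial_jv(x)+O_v(\veps+\mathfrak m_2(x)),\]
where $k^0=\int_\cB K\,dV_{g_1}$ and $k^j=\int_\cB(y_j-x_j)K\,dV_{g_1}=O(\mathfrak m_1)$. Applied to the family defining $S$, this shows that $k^0-\operatorname{Id}$ and $k^j-V^j$ are $O(\veps+\mathfrak m_2)$. This proves \eqref{eq_moment}.

For a fixed smooth function $w$ on $\cB$, write $w\prec\veps^\lambda$ if $\|w\|_{C^k(\cB_\sigma)}\leq C_{k,\lambda'}\veps^{\lambda'}$ for all $k$ and all $\lambda'<\lambda$, uniformly over the parameters satisfying our hypotheses. For an operator, this refers to its coefficients. A bound $O(\veps^\lambda)$ in $L^2(\cB_\sigma)$ implies $w\prec\veps^\lambda$, by interpolation with the bounded high derivatives of $w$. The interpolation constants are uniform because the side lengths of the boxes $\cB_\sigma$ are bounded below. Thus $V\prec\veps^{9/20}$ and $(\cT-S)v\prec\veps^{19/20}$. Since $\cT P_1=P_2\cT$,
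\[(P_2S-SP_1)v=(\cT-S)P_1v-P_2(\cT-S)v\prec\veps^{19/20}.\]
Use this for finitely many $v\in\cD_1$ whose $3$-jets span at every point of $\cB$. We get
\[P_2S-SP_1=(P_2-P_1)+[P_1,V]+(P_2-P_1)V\prec\veps^{19/20}.\]
First, this gives $P_2-P_1\prec\veps^{9/20}$. Hence $(P_2-P_1)V\prec\veps^{9/10}$, and so $(P_2-P_1)+[P_1,V]\prec\veps^{9/10}$. With $P_1$ written as in \eqref{eq_P}, the second order coefficients give
\begin{equation}\label{eq_killing}
\Gamma^{jk}\operatorname{Id}+g_1^{jl}\partial_lV^k+g_1^{kl}\partial_lV^j-V^l\partial_lg_1^{jk}-\tfrac12[L^j,V^k]-\tfrac12[L^k,V^j]\prec\veps^{9/10}.
\end{equation}
Recall that $g_1^{nk}=\delta^{nk}$ and $\Gamma^{nk}=0$. For $j=k=n$, \eqref{eq_killing} reads $2\partial_nV^n-[L^n,V^n]\prec\veps^{9/10}$. Since $V=0$ for $x_n<0$, Gronwall's inequality gives $V^n\prec\veps^{9/10}$. For $j=n$ and $k<n$, \eqref{eq_killing} now reads $\partial_nV^k-\frac12[L^n,V^k]\prec\veps^{9/10}$, so $V^k\prec\veps^{9/10}$ as well. Returning to \eqref{eq_killing}, we conclude that $\Gamma\prec\veps^{9/10}$. This implies \eqref{eq_close} for small $\veps$.
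\end{proof}

\subsection{Recovery of the bundle and operator}
\begin{prop}\label{prop_extend}
There is $\sigma_\infty>0$ such that $\cT v=v$ on $\cB_{\sigma_\infty}$ for all $v\in\cD_1$.
\end{prop}
\begin{proof}
Fix $0<\rho\leq1/40$ with $C_2\rho\leq1/100$. For a small $\veps_0$, define
\[\veps_{j+1}=\veps_j^{5/4},\qquad\kappa_j=\veps_j^\rho,\qquad\beta_0=\tfrac18-\tfrac12c_1,\qquad\beta_{j+1}=\beta_j-2\kappa_j.\]
If $\veps_0$ is small, then $\kappa_{j+1}\leq\kappa_j/2$ and $\beta_j\geq1/8-c_1$ for all $j$. Put $I_j(\sigma)=\veps_j^{1/10}I(\beta_j,\veps_j,\sigma)$, which is nondecreasing in $\sigma$. Whenever $0<\sigma\leq8\kappa_0$ and \eqref{eq_close} holds for $(\veps_j,\sigma)$, Proposition \ref{prop_step} gives
\begin{equation}\label{eq_rec}
I_{j+1}(\sigma-2\kappa_j)\leq\veps_j^{3/200}\big(I_j(\sigma)+1\big)\leq\tfrac14\big(I_j(\sigma)+1\big).
\end{equation}

We first use the shrinking depths $\sigma=8\kappa_j$. For these, \eqref{eq_close} follows from \eqref{eq_flat} if $\veps_0$ is small. Proposition \ref{prop_second}, with $k>1/\rho$, gives $\cG<\veps_0-\beta_0|u|^2$ on $\cB_{8\kappa_0}\times\cB$. So $I_0(8\kappa_0)<\infty$. Since $8\kappa_{j+1}\leq8\kappa_j-2\kappa_j$, we may iterate \eqref{eq_rec} to find $j_0$ with $I_{j_0}(8\kappa_{j_0})\leq1$.

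From then on we keep the depth bounded below. Set $\sigma_{j_0}=8\kappa_{j_0}$ and $\sigma_{j+1}=\sigma_j-2\kappa_j$, so that $\sigma_j\geq\sigma_\infty:=4\kappa_{j_0}$. If $I_j(\sigma_j)\leq1$, then Proposition \ref{prop_moment} supplies \eqref{eq_close}, and \eqref{eq_rec} gives $I_{j+1}(\sigma_{j+1})\leq1$. By induction, \eqref{eq_moment} holds on $\cB_{\sigma_\infty}$ with $\veps=\veps_j$ for every $j\geq j_0$. Letting $j\to\infty$ gives $V=0$ and $\cT v=Sv=v$ there.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_heat} and \ref{thm_main}]
If $\Omega\neq M_2$, then Lemma \ref{lem_coord} and Proposition \ref{prop_extend} give a matched neighborhood of a point of $\partial\Omega$. This is impossible, because $\Omega$ is a component of the largest matched set. So $M_2$ is matched.

The map $\psi:M_2\to M_1$ is an injective local isometry. Its image is open and compact, and therefore equals $M_1$. Thus $\Psi$ is a global bundle isomorphism with $\Psi^*P_1=P_2\Psi^*$. By uniqueness of the matching, it agrees with $\tilde\Psi$ on all of $U$. This proves Theorem \ref{thm_heat}. Theorem \ref{thm_main} follows from Proposition \ref{prop_reduce}, since $P_i$ determines its connection and potential.
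\end{proof}

\begin{thebibliography}{HLOS18}

\bibitem[BK92]{BK} M. Belishev and Y. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations 17 (1992).

\bibitem[BGV92]{BGV} N. Berline, E. Getzler and M. Vergne, \emph{Heat Kernels and Dirac Operators}, Springer, 1992.

\bibitem[CC25]{CC} T. Cai and X. Chen, \emph{Inverse problem for fractional Schr\"odinger equations with drift on closed Riemannian manifolds}, arXiv:2508.16879.

\bibitem[CR25]{CR} X. Cheng and A. R\"uland, \emph{Boundary reconstruction for the anisotropic fractional Calder\'on problem}, arXiv:2502.12287.

\bibitem[Chi22]{Chi} C.-K. K. Chien, \emph{An inverse problem for fractional connection Laplacians}, arXiv preprint, August 2022.

\bibitem[CO23]{CO} M. Choulli and E. M. Ouhabaz, \emph{Fractional anisotropic Calder\'on problem on complete Riemannian manifolds}, arXiv:2303.03764.

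\bibitem[Dav89]{Dav} E. B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge University Press, 1989.

\bibitem[Fei24]{Fei} A. Feizmohammadi, \emph{Fractional Calder\'on problem on a closed Riemannian manifold}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem[FGKU21]{FGKU} A. Feizmohammadi, T. Ghosh, K. Krupchyk and G. Uhlmann, \emph{Fractional anisotropic Calder\'on problem on closed Riemannian manifolds}, arXiv:2112.03480.

\bibitem[FKU26]{FKU} A. Feizmohammadi, K. Krupchyk and G. Uhlmann, \emph{Fractional Calder\'on problem with a potential}, arXiv:2610.06766.

\bibitem[FI96]{FI} A. Fursikov and O. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem[GSU20]{GSU} T. Ghosh, M. Salo and G. Uhlmann, \emph{The Calder\'on problem for the fractional Schr\"odinger equation}, Anal. PDE 13 (2020).

\bibitem[HLOS18]{HLOS} T. Helin, M. Lassas, L. Oksanen and T. Saksala, \emph{Correlation based passive imaging with a white noise source}, J. Math. Pures Appl. 116 (2018).

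\bibitem[H\"or85]{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators IV}, Springer, 1985.

\bibitem[KL97]{KL97} Y. Kurylev and M. Lassas, \emph{The multidimensional Gel'fand inverse problem for non-self-adjoint operators}, Inverse Problems 13 (1997), 1495--1501.

\bibitem[KL98]{KL98} Y. Kurylev and M. Lassas, \emph{Abel--Lidskii bases in non-selfadjoint inverse boundary problem}, Zap. Nauchn. Sem. POMI 250 (1998), 161--190.

\bibitem[KOP18]{KOP} Y. Kurylev, L. Oksanen and G. Paternain, \emph{Inverse problems for the connection Laplacian}, J. Differential Geom. 110 (2018), 457--494.

\bibitem[LL12]{LL} J. Le Rousseau and G. Lebeau, \emph{On Carleman estimates for elliptic and parabolic operators. Applications to unique continuation and control of parabolic equations}, ESAIM Control Optim. Calc. Var. 18 (2012).

\bibitem[Ope26a]{OAIa} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, github.com/openai/math, September 2026.

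\bibitem[Ope26b]{OAIb} OpenAI, \emph{Determination of a metric and a unitary connection from one boundary patch}, preprint, github.com/openai/math, October 2026.

\bibitem[QU22]{QU} H. Quan and G. Uhlmann, \emph{The Calder\'on problem for the fractional Dirac operator}, arXiv preprint, 2022.

\bibitem[See67]{See} R. Seeley, \emph{Complex powers of an elliptic operator}, Proc. Sympos. Pure Math. 10, Amer. Math. Soc., 1967, 288--307.

\bibitem[Yli26]{Yli} L. Ylinen, \emph{Uniqueness and nonuniqueness in the disjoint data inverse problem: a sharp spectral threshold}, arXiv:2610.00871.

\bibitem[Zwo12]{Zwo} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}
\end{document}
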